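\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,right=1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Permanent shocks for an incompressible active scalar\\ with supercritical dissipation}
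\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the incompressible porous media equation with a smooth source and
dissipation $(-\Delta)^{\alpha}$ of any supercritical order $\alpha\in(0,1/2)$.
In every dimension $d\ge3$ we construct a solution which starts from rest, forms
a jump across an entire hyperplane in finite time, and keeps the jump forever.
The solution and its drift are bounded, and all of the level set energy
identities hold. For $d\ge4$, in the presence of a constant throughflow, we also
obtain steady discontinuous solutions with a smooth steady source. The same
construction gives singular solutions whose H\"older exponent is arbitrarily
close to the critical value $1-2\alpha$. The jump is held up against diffusion
by the flux of small convective pulses.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{S.Intro}
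We ask how singular a bounded solution of the drift-diffusion equation
\begin{equation}\label{eq:Main}
\partial_t\theta+u\cdot\nabla\theta+(-\Delta)^{\alpha}\theta=f
\quad\text{in}\quad \R_+\times\T^d
\end{equation}
can be when the source $f$ is smooth and the divergence free drift $u$ is
generated by $\theta$ itself. Here $\T=\R/2\pi\Z$, the scalar $\theta$ has mean
zero, and $u$ is given by Darcy's law
\begin{equation}\label{eq:Darcy}
u=-\nabla\mathsf p-\theta\,\mathbf e_3,\qquad \Div u=0 .
\end{equation}
This is the dissipative incompressible porous media (IPM) equation. As in the
surface quasi-geostrophic (SQG) equation, the map $\theta\mapsto u$ is a
singular integral of order zero.

Equation \eqref{eq:Main} is compatible with the scaling
$\theta\mapsto\rho^{2\alpha-1}\theta(\rho^{2\alpha}t,\rho x)$, while the maximum
principle controls $\theta$ in $L^\infty$ and hence $u$ in $\mathrm{BMO}$. This
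control is critical when $\alpha=1/2$. At that exponent, De Giorgi's method
turns the energy inequalities for the truncations $(\theta-c)_+$ into H\"older
continuity \cite{CV}. For $\alpha<1/2$ the critical space is $C^{1-2\alpha}$ and
the method no longer closes. One might still hope that incompressibility,
together with the relation between $u$ and $\theta$, keeps solutions continuous,
or at least confines their singularities to a small set of times. We show that
both hopes are false for every $\alpha<1/2$.

To test the De Giorgi theory, a singular solution should obey the energy
inequalities on which that theory rests. We ask for somewhat more. Call
$\theta\in C([0,\infty);L^2)$ an \emph{admissible} solution of
\eqref{eq:Main}--\eqref{eq:Darcy} if $\theta$ and $u$ are bounded,
$(-\Delta)^\alpha\theta\in L^\infty_t(L^1_x)$, and
\begin{equation}\label{eq:Renorm}
\partial_tS(\theta)+\Div\big(uS(\theta)\big)
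=S'(\theta)\big(f-(-\Delta)^\alpha\theta\big)
\quad\text{in }\mathcal D',\quad\text{for every }S\in C^1(\R).
\end{equation}
Since
$\|\theta\|_{\dot H^\alpha}^2\le\|\theta\|_{L^\infty}\|(-\Delta)^\alpha\theta\|_{L^1}$,
an admissible solution belongs to $L^\infty_t(H^\alpha_x)$. It satisfies the
energy equality, and its truncations satisfy the same local and global energy
relations as those of a smooth solution. Let
\[
z=3x_1+4x_3\in\T,\qquad \Sigma=\{x\in\T^d: z=0\}.
\]
Thus $\Sigma$ is a flat hypersurface which is inclined with respect to gravity.
The main case of the following theorem is $\beta=0$, in which $\theta$ jumps
across $\Sigma$.

\begin{Thm}\label{Thm:Shock}
Let $d\ge3$, $\alpha\in(0,1/2)$ and $\beta\in[0,1-2\alpha)$. There exist
$T,c_0>0$, a source $f\in C^\infty([0,\infty)\times\T^d)$, and an admissible
solution $\theta$ of \eqref{eq:Main}--\eqref{eq:Darcy} with $\theta(0)=0$, such
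that:
\begin{enumerate}
\item[(i)] $\theta$ and $u$ are smooth outside $[T,\infty)\times\Sigma$.
\item[(ii)] Uniformly for $t\ge T$ and along $\Sigma$,
\begin{equation}\label{eq:Jump}
\theta(t,x)=\big(c_0+o(1)\big)\sgn(z)|z|^{\beta}\quad\text{as }z\to0 .
\end{equation}
\item[(iii)] If $\beta>0$, then $\theta,u\in L^\infty_t(C^{\beta'}_x)$ with
$\beta'=2\alpha\beta/(1-\beta)$.
\item[(iv)] $\theta$ and $f$ are periodic in time for $t\ge2T$.
\end{enumerate}
\end{Thm}

With one more dimension, the stationary equation fails to regularize as well. We
allow a constant horizontal throughflow, which corresponds to a mean pressure
gradient in Darcy's law.

\begin{Thm}\label{Thm:Steady}
Let $d\ge4$, $\alpha\in(0,1/2)$ and $\beta\in[0,1-2\alpha)$. There exist
$c_0>0$, a source $f\in C^\infty(\T^d)$, and a time independent solution of
\[
(c_0\mathbf e_4+u)\cdot\nabla\theta+(-\Delta)^\alpha\theta=f\quad\text{in}\quad\T^d,
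\]
with $u$ given by \eqref{eq:Darcy}, which is admissible for the drift
$c_0\mathbf e_4+u$, is smooth outside $\Sigma$, and satisfies \eqref{eq:Jump}
and (iii).
\end{Thm}

We first compare these statements with the regularity theory. For divergence free
drifts in a critical space, H\"older estimates are due to Caffarelli-Vasseur
\cite{CV} when $\alpha=1/2$, to Constantin-Wu \cite{CW2} when $\alpha<1/2$, and
to Delgadino-Smith \cite{DS} when $\alpha\in(1/2,1)$. The discussion of
sharpness in \cite{DS} was the starting point of this work. Critical SQG is
globally regular \cite{CV,KNV}, and the De Giorgi estimate survives the addition
of a source \cite{CD}. The dissipative IPM equation, including its long time
behavior with a source, was studied by Castro-C\'ordoba-Gancedo-Orive
\cite{CCGO}. For supercritical SQG, Constantin-Wu \cite{CW1} proved that
solutions with H\"older exponent above $1-2\alpha$ are smooth. Since
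$\beta'\to1-2\alpha$ as $\beta\to1-2\alpha$, our theorems show that no criterion
of this type with a smaller exponent can hold for
\eqref{eq:Main}--\eqref{eq:Darcy}. Unforced supercritical SQG is also known to
regularize eventually \cite{Sil,Dab}. The solutions above never do, and their
singular set has codimension one however close $\alpha$ is to $1/2$.

On the side of singularities, Silvestre-Vicol-Zlato\v s \cite{SVZ} showed that
continuity can be lost in the linear problem, where a singular drift is
prescribed. In the nonlinear problem with $\alpha<1/2$, shocks are known for the
Burgers equation \cite{ADV,KNS}, whose drift is compressive. Convex integration
produces rough solutions of inviscid IPM \cite{CFG,IV} and very weak stationary
solutions of active scalar equations \cite{Gis}, but these are not constructed
to satisfy \eqref{eq:Renorm}. Blow-up of smooth solutions of inviscid IPM was
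proved with a source by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and by
Alp\"oge-Buckmaster-Coiculescu \cite{ABC}, and without a source in recent
preprints of Dai \cite{Dai} and Zheng \cite{Zhe}. These results concern the
blow-up of the gradient at a first singular time; in \cite{ABC}, for instance,
the solution stays bounded in every $C^\gamma$ with $\gamma<1$. Here the
dissipation is present, the scalar itself becomes discontinuous, and the
singularity is sustained for all later times.

The mechanism is as follows. Put heavy fluid above light fluid, with a jump
across $\Sigma$. Fractional diffusion erodes the jump at the rate
$|z|^{-2\alpha}$, and this loss can be offset by a flux of size
$|z|^{1-2\alpha}$. The required flux tends to zero at $\Sigma$ exactly when
$\alpha<1/2$. It can therefore be carried by waves whose amplitude tends to
zero, even though the jump has size one. The unstable stratification amplifies
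these waves from negligible seeds. Because $\Sigma$ is inclined, the
stratification also drives a shear flow, which tilts each wave until diffusion
destroys it. Each wave is thus a pulse with a Gaussian envelope in time. We
place a train of pulses at every dyadic distance from $\Sigma$, and let the
envelopes travel across the layer. The fluctuations of the flux then oscillate
in space, so that $(-\Delta)^\alpha$ does not couple distant scales. This
reduces the construction to a local problem, which we solve to infinite order.

Several ingredients come from earlier work. The idea of pulses that grow from
tiny seeds and supply the flux missing from a singular background, with further
corrections making the residual smooth, is taken from OpenAI's construction for
the forced Navier-Stokes equations \cite{OAI}; see also Lei-Ren \cite{LR}. The
phase and amplitude equations go back to \cite{FV,LH}, and were used for IPM in
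\cite{CMZ}. Our mean profile is a subsolution in the sense of convex integration
\cite{Sze}, and we separate the supports of the waves as in \cite{DSz}. The
picture of nested layers of ever finer convection goes back to Busse; see
\cite{BJ}. The proof itself is self-contained.

We finish with what is not proved. The source is used in an essential way, to
sustain the large scales, to seed the pulses, and to absorb smooth errors. So the
theorems do not decide whether the unforced supercritical equation is globally
regular. The pulses need two directions tangent to $\Sigma$ and a convective
instability, so neither $d=2$ nor SQG is covered. We make no claim that the
solutions are stable.

\section{Preliminaries}\label{S.Prelim}

\subsection{Inclined coordinates}
We prove both theorems at once, using a parameter $\kappa\in\{0,1\}$. For
functions of $(t,s,y,z)\in\R\times\T^3$, set
\[
\nabla=(\partial_s,\partial_y,\partial_z,\kappa\partial_t),\qquad
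\Delta=\nabla\cdot\nabla,\qquad \Lambda=(-\Delta)^\alpha,\qquad
e=(e_1,0,e_3,0)=\big(\tfrac35,0,\tfrac45,0\big).
\]
When $\kappa=1$, all functions are $2\pi$-periodic in $t$, which serves as a
fourth space variable. Let $\cM$ be the Fourier multiplier with symbol
\[
m(\xi)=\frac{(e\cdot\xi)\,\xi}{|\xi|^2}-e .
\]
We will solve
\begin{equation}\label{eq:Reduced}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=f,\qquad u=\cM\theta .
\end{equation}
Two properties of $\cM$ are important. The first is that $m(\xi)\cdot\xi=0$. The
second is that $\cM$ acts locally on Laplacians:
\begin{equation}\label{eq:Local}
\cM\Delta\Psi=\nabla(e\cdot\nabla\Psi)-e\,\Delta\Psi .
\end{equation}

\subsection{Profiles}\label{SS.Profiles}
If $\kappa=0$, let $\lambda(t)=\exp(-1-\frac1{1-t})$ for $t<1$ and
$\lambda(t)=0$ for $t\ge1$. If $\kappa=1$, let $\lambda\equiv0$. This will be the
thickness of the front. Note that
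$|\lambda^{(n)}|\le C_n\lambda|\log\lambda|^{2n}$. For $|z|\le\pi$ define
\[
r=r(t,z)=\sqrt{z^2+\lambda(t)^2},\qquad L=\log(1/r).
\]
The singular set will be $\{r=0\}$. With $\delta=(1-2\alpha-\beta)/8>0$, we
introduce a small parameter, an amplitude and a rate:
\begin{equation}\label{eq:Scales}
\eps=r^\delta,\qquad b=r^\beta,\qquad g=b/r,\qquad\text{so that}\qquad
g\eps^8=r^{-2\alpha}.
\end{equation}
We also set $r_j=2^{-j}$ and $P_j=2\pi\,2^{-\lfloor(1-\beta-\delta)j\rfloor}$.
Then $P_{j+1}\in\{P_j,P_j/2\}$, and $P_j$ is comparable to $(\eps g)^{-1}$ when
$r$ is comparable to $r_j$.

\begin{Def}\label{D.Profile}
The class $\cS$ of \emph{profiles} consists of the smooth real functions
$A(t,z,\zeta)$, defined for all small $r>0$ and all $\zeta\in\R$, such that:
\begin{enumerate}
\item[(a)] for all $n_1,n_2,n_3$ there are $C,M$ with
$|\partial_t^{n_1}\partial_z^{n_2}\partial_\zeta^{n_3}A|\le Cr^{-n_2}(\eps g)^{n_3}L^M$;
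\item[(b)] for each $i\ge0$, $A$ is $P_i$-periodic in $\zeta$ where $r<r_i$;
\item[(c)] $A$ does not depend on $t$ on the set $\{\lambda(t)=0\}$.
\end{enumerate}
We write $\av A$ for the mean in $\zeta$, and call $A$ \emph{slow} if $A=\av A$.
\end{Def}

The pulses at distance $r_j$ from the singular set will live in the union of
intervals
\[
I_j=\big\{\zeta:\operatorname{dist}\big(\zeta,(c_j+\Z)P_j\big)<P_j/20\big\},
\qquad c_j=0\ \text{ for $j$ even},\quad c_j=1/3\ \text{ for $j$ odd}.
\]
The centers of $I_j$ and those of $I_{j+1}$ are at least $P_j/6$ apart. Hence
\begin{equation}\label{eq:Disjoint}
I_j\cap I_{j+1}=\emptyset .
\end{equation}
On $I_j$, let $\tau$ be $\zeta$ minus the nearest center. Let
$\eta_j(\zeta)=\eta(\tau/P_j)$, where $\eta\in C_c^\infty(-1/20,1/20)$ equals $1$
on $[-1/40,1/40]$. Let $\chi_j=\chi(r/r_j)$, where $\chi\in C_c^\infty(1/2,2)$ is
chosen so that $\sum_{j\in\Z}\chi_j^2=1$ for $r>0$.

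\begin{Def}
The class $\cP$ of \emph{pulse profiles} consists of the sequences of smooth
real functions $B_j(t,z,\zeta,\varphi)$, defined for all large $j$ on
\[
r_j/4<r<4r_j,\qquad \zeta\in I_j,\qquad\varphi\in\T,
\]
which satisfy (b) for $i\le j$ and (c), and which satisfy (a) uniformly in $j$
together with all their $\varphi$-derivatives. We write $\overline B$ for the
mean in $\varphi$. The subclass $\cW$ consists of those $B$ for which
$\overline B=0$ and $B_j$ vanishes outside the support of $\chi_j$.
\end{Def}

We usually omit the index $j$. Both $\cS$ and $\cP$ are algebras, and a profile
restricts to a pulse profile. If an element is bounded below by $cL^{-M}$, then
its real powers lie in the same class. If $B\in\cP$ is independent of $\varphi$
and $B_j$ vanishes outside the support of $\chi_j$, then
$\sum_j\eta_j^2B_j\in\cS$.

An operator has \emph{size} $w$ if it maps $r^\mu\cS$ to $wr^\mu\cS$ for every
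$\mu$, or does the same in $\cP$. Thus $\partial_t$, $\partial_z$ and
$\partial_\zeta$ have sizes $1$, $1/r$ and $\eps g$. By (b) and Fourier series,
$|\partial_\zeta|^{\gamma}\partial_\zeta^{-n}$ has size $(\eps g)^{\gamma-n}$ on
profiles of mean zero. Fourier multipliers in $\varphi$ of polynomial growth have
size $1$. Integration in $\zeta$ from the nearest center, which we denote by
$\mathcal I$, has size $(\eps g)^{-1}$ on $\cP$.

An element of $\bigcap_\mu r^\mu\cS$ or $\bigcap_\mu r^\mu\cP$ is called
\emph{flat}, and $\equiv$ denotes equality up to a flat term. We use the same
words for functions of $(t,s,y,z)$ all of whose derivatives are $O(r^N)$ for
every $N$. Fix an even cutoff $\chi_*\in C_c^\infty(-1/2,1/2)$ which equals $1$
on $[-1/4,1/4]$. The next statement is Borel's lemma.

\begin{Lem}\label{L.Borel}
Let $A_n\in r^{\mu_n}\cS$ with $\mu_n$ increasing to infinity. There is an $A$,
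unique up to a flat term, such that $A-\sum_{n<N}A_n\in r^{\mu_N}\cS$ for every
$N$. We write $A\sim\sum A_n$. The same holds in $\cP$ and $\cW$, and the sum
can be taken slow, of mean zero, or independent of $\varphi$ if the terms are.
\end{Lem}
\begin{proof}
Put $A=\sum_n\chi_*(r/\rho_n)A_n$. The cutoffs are slow and satisfy (a) uniformly
in $\rho_n$. Choose $\rho_n\to0$ so fast that, whenever $\mu_n>0$, the
derivatives of order at most $n$ of the $n$th term, normalized as in (a), are at
most $2^{-n}r^{\mu_n/2}$. Since $(1-\chi_*(r/\rho_n))A_n$ is flat, the claim
follows.
\end{proof}

In particular, the identity plus an operator of size $r^\mu$ with $\mu>0$ can be
inverted, up to flat terms, by a Neumann series.

Profiles will be evaluated at
\[
\zeta=Z(t,z)=t-h(t,z),\qquad h=z\,r^{-\beta-2\delta}.
\]
Since $\beta+2\delta<1$, the derivative $\partial_zh$ is comparable to
$(b\eps^2)^{-1}$. Moreover $\partial_th\in(g\eps^2)^{-1}\cS$. The chain rule
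leads to the commuting operators
\[
D_t=\partial_\zeta+\cE,\quad \cE=\partial_t-(\partial_th)\partial_\zeta,\qquad
D_z=\partial_z-(\partial_zh)\partial_\zeta,\qquad \bD=(0,0,D_z,\kappa D_t).
\]
They satisfy $\av{D_tA}=\partial_t\av A$ and $\av{D_zA}=\partial_z\av A$. Using
$\eps^{-1}\le g\eps^7$, we record that
\begin{equation}\label{eq:Sizes}
\cE\text{ has size }g\eps^7,\qquad D_t\text{ has size }g\eps,\qquad
\bD\text{ has size }(\eps r)^{-1}.
\end{equation}

\subsection{The fractional Laplacian of an oscillatory function}
The operator $\Lambda$ is non-local, but on a rapidly oscillating function it
acts as a series of differential operators. This is classical, and we include
the short proof in the form that we need. Let $\Phi$ be a real phase and
$\xi=\nabla\Phi$. Consider the formal sum over multi-indices
\begin{equation}\label{eq:Formal}
\sum_\nu\frac{\partial_\xi^\nu|\xi|^{2\alpha}}{\nu!}\bigg|_{\xi=\xi(x)}
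(-i\partial_{x'})^\nu\Big(A(x')e^{i(\Phi(x')-\Phi(x)-\xi(x)\cdot(x'-x))}\Big)\bigg|_{x'=x}.
\end{equation}
A term in which $n'$ factors come from differentiating the exponential has
$n'\le|\nu|/2$, and carries $n=|\nu|-n'$ derivatives on $\xi$ and $A$. Grouping by
$n$, we write \eqref{eq:Formal} as $\sum_n(-i)^n\Lambda_n[\xi]A$. Then
$\Lambda_n[\xi]A$ is a finite sum with real coefficients, is linear in $A$,
contains $n$ derivatives in total, and satisfies
\begin{equation}\label{eq:Homog}
\Lambda_0[\xi]=|\xi|^{2\alpha},\qquad
\Lambda_n[l\xi]=|l|^{2\alpha}l^{-n}\Lambda_n[\xi]\quad(l\in\R\setminus\{0\}).
\end{equation}

\begin{Lem}\label{L.Expansion}
Let $1\le\mu\le K$. Let $A$ be smooth on $\T^3$ or $\T^4$, and let $\Phi$ be a
smooth $\T$-valued function on the $\mu^{-1}$-neighborhood of its support. Assume
\[
|\nabla\Phi|\ge K,\qquad|\partial^\nu\nabla\Phi|\le C_\nu K\mu^{|\nu|}\ \ (\nu\ne0),
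\qquad|\partial^\nu A|\le C_\nu\mu^{|\nu|}.
\]
Then for every $N\ge1$, with $C$ depending only on $N$, $\alpha$ and the $C_\nu$,
\[
\Big\|\Lambda(Ae^{i\Phi})-e^{i\Phi}\sum_{n<N}(-i)^n\Lambda_n[\nabla\Phi]A\Big\|_{L^\infty}
\le CK^5(\mu/K)^N .
\]
\end{Lem}
\begin{proof}
Fix a point $x$ and put $\rho=(\mu K)^{-1/2}$. Use a partition of unity at scale
$\rho$ to split $Ae^{i\Phi}$ into at most $CK^4$ pieces with supports of diameter
less than $\rho$, with one cutoff equal to $1$ near $x$. For a piece $w$, let
$\xi_0$ be the value of $\nabla\Phi$ at a point of its support, namely at $x$ if
$x$ lies in the support. The hypotheses give
$|(-i\partial-\xi_0)^\nu w|\le C\rho^{-|\nu|}$. Integration by parts then shows
that
\[
\sum_l|l-\xi_0|^{2N}|\hat w(l)|\le C\rho^{-2N}.
\]
For every $l$, the symbol $|l|^{2\alpha}$ differs from its Taylor polynomial of
degree $2N-1$ at $\xi_0$ by at most $CK^{2\alpha-2N}|l-\xi_0|^{2N}$. So $\Lambda w$
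equals the corresponding differential operator applied to $w$, up to a uniform
error $CK^{2\alpha}(\mu/K)^N$. At $x$, these differential operators sum to the
part of \eqref{eq:Formal} with $|\nu|<2N$, multiplied by $e^{i\Phi(x)}$. The terms
in that part with $n\ge N$ are also bounded by $CK^{2\alpha}(\mu/K)^N$.
\end{proof}

\section{The Mean Profile}\label{S.Mean}
In this section we prescribe the large scale part of the solution and compute the
flux needed to sustain it. Two signs matter. The gradient must be positive, so
that waves can grow. The flux must point downward, since that is the direction in
which such waves carry heavy fluid. Define, for $|z|\le\pi$,
\begin{equation}\label{eq:Mean}
\bar\theta(t,z)=\chi_*(z)\,z\,r^{\beta-1}\big(1+L^{-1}\big),
\end{equation}
and extend it periodically. On the support of $\chi_*$ we have $r<2/3$, so $L$ is
bounded below. The function $\bar\theta$ is odd in $z$, belongs to $b\cS$, and
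generates the shear flow $\cM\bar\theta=(-e_1\bar\theta,0,0,0)$. For small $r$,
its gradient is
\begin{equation}\label{eq:Gradient}
G:=\partial_z\bar\theta
=g\Big[\frac{\lambda^2+\beta z^2}{r^2}\big(1+L^{-1}\big)+\frac{z^2}{r^2L^2}\Big],
\qquad\text{so that}\qquad \frac g{L^2}\le G\le3g .
\end{equation}
The factor $1+L^{-1}$ is there to give the lower bound when $\beta=0$.

\begin{Lem}\label{L.Flux}
The function $\partial_t\bar\theta+\Lambda\bar\theta$ is smooth on $\{r>0\}$.
There is a slow $E\in b^2\eps^8\cS$ such that, for small $r$,
\[
\partial_t\bar\theta+\Lambda\bar\theta=\partial_zE,\qquad E\ge c\,b^2\eps^8 .
\]
\end{Lem}
\begin{proof}
Note that $b^2\eps^8=r^{1+\beta-2\alpha}$. On functions of $z$ alone, $\Lambda$ is
$\partial_z$ composed with convolution by
$\gamma(z)=c_\alpha\sgn(z)|z|^{-2\alpha}$, where $c_\alpha>0$. This kernel is
locally integrable because $\alpha<1/2$. For an odd function $w$ on $\R$ we
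therefore have $\Lambda w=\partial_z\cK w$, where
\[
\cK w(z)=\int_0^\infty K(z,z')w(z')\,dz',\qquad
K(z,z')=\gamma(z-z')-\gamma(z+z')+2\gamma(z').
\]
We define
\[
E=\lambda^{1+\beta-2\alpha}+\int_0^z\partial_t\bar\theta\,dz'+\cK\bar\theta .
\]

The first step is the upper bound. The first term belongs to $b^2\eps^8\cS$, and
the second to the smaller class $br\cS$. For the third, fix $(t,z)$ with
$r=r(t,z)>0$ and let $w=\partial_t^{n_1}\bar\theta(t,\cdot)$. Using even cutoffs
at scale $r$, split $w$ into three pieces.
\begin{itemize}
\item The first piece is supported where $\big||z'|-|z|\big|\le r/2$. There
$r(t,z')$ is comparable to $r$, and we let the $z$-derivatives fall on the piece.
\item The second is supported in $|z'|\le4r$, at distance at least $r/4$ from
$\pm z$. There $|w|\le Cb\,|\log|z'||^M$, and we differentiate the kernel.
\item The third is supported in $|z'|\ge2r$. There the kernel is a second
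difference, so that $|\partial_z^{n_2}K|\le Cr^{2-n_2}|z'|^{-2-2\alpha}$.
Moreover $|w|\le C|z'|^\beta L^M$ for $2r\le|z'|\le\pi$, and $w$ has bounded $L^1$
norm on each period.
\end{itemize}
Each piece contributes at most $Cr^{1+\beta-2\alpha-n_2}L^M$ to
$\partial_z^{n_2}\cK w$. The time derivatives of $\bar\theta$ are dominated by
integrable powers of $|\log|z'||$, which justifies differentiating under the
integrals, including at $t=1$. The same splitting shows that $\Lambda\bar\theta$ is
smooth wherever $r>0$.

The second step is the lower bound. Take any sequence of points with $r\to0$ along
which $(z/r,\lambda/r)$ converges, to $(z_0,\lambda_0)$ say. Then
\[
r^{-\beta}\bar\theta(t,rz')\longrightarrow
w_0(z')=z'\,(z'^2+\lambda_0^2)^{(\beta-1)/2}\qquad(z'\neq0),
\]
and these functions are bounded by $C(1+|z'|)^\beta$. By scaling and dominated
convergence,
\[
E/r^{1+\beta-2\alpha}\longrightarrow\lambda_0^{1+\beta-2\alpha}+\cK w_0(z_0).
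\]
The derivative $w_0'$ is even and strictly decreasing on $(0,\infty)$, except when
$\beta=\lambda_0=0$, where it is twice the Dirac mass. In all cases
\[
\partial_z\cK w_0(z)=\int_0^\infty\gamma(x)\big(w_0'(z-x)-w_0'(z+x)\big)\,dx>0
\qquad\text{for }z>0 .
\]
Since $\cK w_0$ is even and vanishes at $0$, and $(z_0,\lambda_0)\ne0$, the limit is
positive. Compactness of the unit circle completes the proof.
\end{proof}

\section{Convective Pulses}\label{S.Pulses}
We next choose the waves which carry the flux $E$. A wave with local frequency
$\xi=(q,k,p,0)$ on the background $\bar\theta$ grows at the rate
\[
\sigma(\xi)=-m_3(\xi)\,G-|\xi|^{2\alpha},
\]
while the shear changes its normal frequency according to $\partial_tp=e_1qG$. We
take $q$ much smaller than $k$, so that $-m_3$ is close to $e_3k^2/(k^2+p^2)$ and
$p$ changes slowly. The wave peaks when $p$ passes through the positive zero of
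$\sigma$.

All of the following objects are defined on $\{r_j/4<r<4r_j\}$, for large $j$.
\begin{itemize}
\item The frequency $k=k_j$ is the largest integer such that
$4k^{2\alpha}\le e_3g/L^2$ throughout this set. Thus $k^{2\alpha}$ is comparable to
$g/j^2$.
\item The frequency along the slope is the integer
$q=q_j=\lceil j^7r_j^{2\delta}k_j\rceil$. Thus $q\in k\eps^2\cP$.
\item The neutral frequency $p_0(t,z)>0$ is defined by
$(k^2+p_0^2)^{1+\alpha}=e_3Gk^2$. By \eqref{eq:Gradient}, $k\le p_0\le Cjk$ and
$p_0\in k\cP$.
\item The flux coefficient, the curvature of the pulse, and its envelope are
\[
a=\frac{e_3k^2}{k^2+p_0^2},\qquad
\Gamma=(2+2\alpha)\,e_1qG\,p_0\,(k^2+p_0^2)^{\alpha-1},\qquad
Q=\exp\big(-\Gamma\tau^2/2\big).
\]
\end{itemize}
By \eqref{eq:Scales}, $(kr)^{2\alpha}$ is comparable to $\eps^{-8}j^{-2}$. Since
$2\alpha<1$, this gives the separation of scales
\begin{equation}\label{eq:Separation}
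(k\eps r)^{-1}\le\eps^7 .
\end{equation}

\begin{Lem}\label{L.Pulse}
The following statements hold.
\begin{enumerate}
\item[(i)] $\Gamma\tau^2$ and $Q$ belong to $\cP$, and $Q\le e^{-cj^2}$ where
$\eta_j\ne1$.
\item[(ii)] The slow profile $H=\frac12\sum_j\chi_j^2\,a_j\av{\eta_j^2Q_j^2}$
belongs to $\cS$, and $H\ge cL^{-M}$ for some $M$.
\item[(iii)] Let $\xi=(q,k,p,\kappa\omega)$, where $\omega$ and
$p-p_0-e_1qG\tau$ belong to $k\eps^2\cP$. Then
\[
m_3(\xi)+a\in\eps\cP,\qquad\sigma(\xi)\in g\eps\cP,\qquad
\sigma(\xi)+\Gamma\tau\in g\eps^2\cP .
\]
\end{enumerate}
\end{Lem}
\begin{proof}
We have $\Gamma\in g^2\eps^2\cP$ and $\tau\in(\eps g)^{-1}\cP$, so that
$\Gamma\tau^2$ and $Q$ lie in $\cP$. Next,
\[
G\ge cg/j^2,\qquad(k^2+p_0^2)^\alpha\ge cg/j^2,\qquad
\frac{p_0}{k^2+p_0^2}\ge\frac c{jk},\qquad q\ge cj^7\eps^2k .
\]
Multiplying these gives $\Gamma P_j^2\ge cj^2$, which proves (i). For (ii), note
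that $a\ge c/j^2$, and that $\av{\eta_j^2Q_j^2}\ge c(\Gamma P_j^2)^{-1/2}$ is bounded
below by a negative power of $j$.

For (iii), observe that $m_3(\xi)$ and $|\xi/k|^{2\alpha}$ are smooth functions of
$\xi/k$ on the hyperplane $\{\xi_2/k=1\}$, with bounded derivatives. We expand
around $\xi_0=(0,k,p_0,0)$. There $m_3=-a$, $\sigma=0$, and
\[
\partial_p\sigma=-(2+2\alpha)\,p_0\,(k^2+p_0^2)^{\alpha-1}.
\]
The increment $\xi-\xi_0$ is $(0,0,e_1qG\tau,0)\in k\eps\cP$ plus an element of
$k\eps^2\cP$. Taylor's formula with integral remainder gives the three claims.
\end{proof}

By (i), conjugation by $Q$ does not change the size of $\partial_t$, $\partial_z$
or $\partial_\zeta$. Also, the cutoff $\eta_j$ can be inserted in front of any
element of $r^\mu Q\cP$ at the price of a flat error. By (ii) and
Lemma~\ref{L.Flux}, the leading amplitude
\begin{equation}\label{eq:A0}
A_0=(E/H)^{1/2}\quad\text{satisfies}\quad
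A_0\in b\eps^4\cS,\qquad(HA_0)^{-1}\in(b\eps^4)^{-1}\cS .
\end{equation}
It is chosen so that the waves $\chi_jA_0Q_j\cos\varphi$ carry the mean flux $-E$
to leading order.

\section{The Profile Equations}\label{S.Profiles}
The waves of Section~\ref{S.Pulses} leave errors which are unbounded as $r\to0$.
Their harmonics must be cancelled and their amplitude adjusted. Their flux
fluctuates in $\zeta$, which imprints a ripple $\varrho$ on the mean profile, and
the flow of this ripple shifts their phases. In this section we make all four
corrections at once. The result is Proposition~\ref{P.Profiles}.

\subsection{The ansatz}
Let $\cX$ be the linear space of quadruples $X=(A',B,\varrho,p')$ such that
\[
A'\in b\eps^{9/2}\cS,\qquad B\in b\eps^5\cW,\qquad
\varrho\in b\eps^6\cS,\qquad p'\in k\eps^3\cP,
\]
where $A'$ is slow, $\av\varrho=0$, and $p'$ is independent of $\varphi$. Each $X$
determines the following objects, up to flat terms.

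\emph{The layered part.} Put $\Theta=\bar\theta+\varrho$. The operator
$\bD\cdot\bD$ differs from $|\nabla Z|^2\partial_\zeta^2$ by an operator of size
$\eps(\eps r)^{-2}$. A Neumann series therefore gives a mean zero
$R\in(\eps r)^2b\eps^6\cS$ with $\bD\cdot\bD R\equiv\varrho$. Following
\eqref{eq:Local}, the velocity of $\Theta$ is
\begin{equation}\label{eq:U}
U=(-e_1\Theta,\,0,\,U_3,\,U_4),\qquad
U_3=-\kappa e_3D_t^2R\in b\eps^{10}\cS,\qquad
U_4=\kappa e_3D_tD_zR\in b\eps^8\cS .
\end{equation}
Note that $\bD\cdot U=0$ and that $U\cdot\bD$ has size $g\eps^9$. We also define
\[
\Lambda^\sharp\varrho\sim\sum_n\Lambda_n[\nabla Z]\,
|\partial_\zeta|^{2\alpha}\partial_\zeta^{-n}\varrho,
\]
where the derivatives in $\Lambda_n$ are taken at fixed $\zeta$. The $n$th term has
size $(\eps r)^{-2\alpha}\eps^n$. Hence $\Lambda^\sharp$ has size $g\eps^7$ on
profiles of mean zero.

\emph{The frequency.} Put
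\begin{equation}\label{eq:Xi}
p=p_0+e_1qG\tau+p',\qquad\omega=\frac{e_1q\Theta-U_3p}{1+U_4},\qquad
\xi=(q,k,p,\kappa\omega),\qquad\nabla^\sharp=\xi\,\partial_\varphi+\bD .
\end{equation}
The time frequency $\omega$ is chosen so that the phase is transported by $U$.
Indeed,
\begin{equation}\label{eq:Eikonal}
\omega+U\cdot\xi=0,\qquad\text{and}\qquad\omega-e_1q\bar\theta\in kb\eps^8\cP .
\end{equation}
In particular Lemma~\ref{L.Pulse}(iii) applies to $\xi$.

\emph{The wave.} Put $A=A_0+A'$ and
\[
W=Q\,\big(\chi_jA\cos\varphi+B\big)\in b\eps^4Q\cW .
\]
The operator $\nabla^\sharp\cdot\nabla^\sharp$ differs from
$|\xi|^2\partial_\varphi^2$ by an operator of size $k(\eps r)^{-1}$, and
$|\xi|\ge k$. By \eqref{eq:Separation}, a Neumann series gives
$\psi\in k^{-2}b\eps^4Q\cW$ with $\nabla^\sharp\cdot\nabla^\sharp\psi\equiv W$. The
velocity, dissipation and flux of the wave are
\[
V=\nabla^\sharp(e\cdot\nabla^\sharp\psi)-eW,\qquad
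\Lambda^\sharp W\sim\sum_n\Lambda_n[\xi]\,|\partial_\varphi|^{2\alpha}\partial_\varphi^{-n}W,
\qquad F=\sum_j\eta_j^2\,\overline{V_jW_j}\in b^2\eps^8\cS .
\]
Here the derivatives in $\Lambda_n$ are replaced by the components of $\bD$, and the
factor $Q$ is kept outside all asymptotic sums. Separating the leading terms, we
find
\begin{equation}\label{eq:Leading}
V-m(\xi)W\in(k\eps r)^{-1}\,b\eps^4Q\cW,\qquad
\Lambda^\sharp W-|\xi|^{2\alpha}|\partial_\varphi|^{2\alpha}W\in gb\eps^{11}Q\cW .
\end{equation}

\begin{Prop}\label{P.Profiles}
There exists $X\in\cX$ such that
\begin{align}
D_tp-D_z\omega&\equiv0,\label{eq:PhaseEq}\\
D_tW+U\cdot\bD W+V\cdot\bD\Theta+\Lambda^\sharp W
+V\cdot\nabla^\sharp W-\overline{V\cdot\nabla^\sharp W}&\equiv0,\label{eq:WaveEq}\\
\partial_zE+D_t\varrho+\Lambda^\sharp\varrho+U\cdot\bD\Theta+\bD\cdot F&\equiv0 .
\label{eq:MeanEq}
\end{align}
\end{Prop}

\subsection{Reduction to a fixed point}
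We begin with \eqref{eq:PhaseEq}. Since $\partial_\zeta p=e_1qG+\partial_\zeta p'$ and
$D_z\bar\theta=G$, this equation follows from
\begin{equation}\label{eq:Fixp}
p'\equiv\mathcal I\big[D_z(\omega-e_1q\bar\theta)-\cE p\big].
\end{equation}

Next we turn to \eqref{eq:WaveEq}. As $\kappa\partial_t\bar\theta=0$, we have
$V\cdot\bD\bar\theta=V_3G$. With $\sigma=\sigma(\xi)$, the left side of
\eqref{eq:WaveEq} is therefore
\[
D_tW-\sigma W+|\xi|^{2\alpha}\big(|\partial_\varphi|^{2\alpha}-1\big)W+\cN,
\]
where
\begin{align*}
\cN={}&U\cdot\bD W+V\cdot\bD\varrho+\big(V_3-m_3(\xi)W\big)G
+\big(\Lambda^\sharp W-|\xi|^{2\alpha}|\partial_\varphi|^{2\alpha}W\big)\\
&+\big(V\cdot\nabla^\sharp W-\overline{V\cdot\nabla^\sharp W}\big).
\end{align*}
The first four terms lie in $gb\eps^nQ\cW$ with $n=13,9,11,11$. For the last one,
the identity $m(\xi)\cdot\xi=0$ gives
\[
V\cdot\nabla^\sharp W=\big(V-m(\xi)W\big)\cdot\xi\;\partial_\varphi W+V\cdot\bD W .
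\]
By \eqref{eq:Leading} and \eqref{eq:Sizes}, both terms on the right belong to
$(\eps r)^{-1}b^2\eps^8Q^2\cP$. Hence
\begin{equation}\label{eq:N}
\cN\in gb\eps^7Q\cW .
\end{equation}
Let $\Pi_1$ be the projection onto the harmonics $e^{\pm i\varphi}$, and $\Pi_2$ the
projection onto the harmonics $e^{in\varphi}$ with $|n|\ge2$. The operator
$|\partial_\varphi|^{2\alpha}-1$ vanishes on the range of $\Pi_1$ and is invertible
on the range of $\Pi_2$. Moreover $(\partial_\zeta+\Gamma\tau)W=Q\,\partial_\zeta B$.
So \eqref{eq:WaveEq} follows from
\begin{align}
\Pi_1B&\equiv-\mathcal I\,Q^{-1}\Pi_1\big[\cE W-(\sigma+\Gamma\tau)W+\cN\big],
\label{eq:FixB1}\\
\Pi_2B&\equiv-Q^{-1}|\xi|^{-2\alpha}\big(|\partial_\varphi|^{2\alpha}-1\big)^{-1}
\big[(D_t-\sigma)\Pi_2W+\Pi_2\cN\big].\label{eq:FixB2}
\end{align}

Finally we split \eqref{eq:MeanEq} into its oscillating part and its mean in
$\zeta$. The oscillating part follows from
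\begin{equation}\label{eq:Fixrho}
\varrho\equiv-\partial_\zeta^{-1}\big(J-\av J\big),\qquad
J=\bD\cdot F+\cE\varrho+\Lambda^\sharp\varrho+U\cdot\bD\Theta .
\end{equation}
For the mean, we use $U\cdot\bD\Theta=\bD\cdot(U\Theta)$ and $\av{U_3}=0$, and recall
that profiles do not depend on $t$ when $\kappa=1$. The mean of the left side of
\eqref{eq:MeanEq} is then $\partial_z\big(E+\av{F_3+U_3\varrho}\big)$. Put
\[
Y=\av{F_3+U_3\varrho}+HA^2 .
\]
Since $E=HA_0^2$, the mean is flat provided that
\begin{equation}\label{eq:FixA}
A'\equiv(2HA_0)^{-1}\big(Y-HA'^2\big).
\end{equation}
By the definition of $H$, the leading terms of $Y$ cancel, and we are left with
\begin{equation}\label{eq:Y}
Y=\Big\langle U_3\varrho+\sum_j\eta_j^2\Big[\overline{(V_3-m_3W)W}+(m_3+a)\overline{W^2}
-aQ^2\,\overline{(2\chi_jA\cos\varphi+B)B}\Big]\Big\rangle .
\end{equation}
Every term in \eqref{eq:Y} belongs to $b^2\eps^9\cS$.

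\subsection{Proof of Proposition \ref{P.Profiles}}
Let $\cT X$ be the quadruple given by the right sides of \eqref{eq:FixA},
\eqref{eq:FixB1}--\eqref{eq:FixB2}, \eqref{eq:Fixrho} and \eqref{eq:Fixp}. The map
$\cT$ loses derivatives. This does no harm, because each iteration gains a fixed
power of $r$.

\begin{Claim}\label{C.Contraction}
The map $\cT$ sends $\cX$ to $\cX$. If $X,\tilde X\in\cX$ and
$X-\tilde X\in\eps^\mu\cX$ with $\mu\ge0$, then
$\cT X-\cT\tilde X\in\eps^{\mu+1/2}\cX$.
\end{Claim}
\begin{proof}
For a quantity depending on $X$, let $[\,\cdot\,]$ denote the difference of its
values at $X$ and $\tilde X$, divided by $\eps^\mu$. All of our quantities are built
by products, by fixed linear operators of known size, by smooth functions of $\xi/k$
and $U_4$, and by asymptotic sums of these. We estimate $[\,\cdot\,]$ by changing one
factor at a time and using the fundamental theorem of calculus. In particular, the
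bounds in \eqref{eq:U}, \eqref{eq:Eikonal}, \eqref{eq:Leading}, \eqref{eq:N} and
\eqref{eq:Y} also hold for the corresponding differences. Since $A_0$ and
$p_0+e_1qG\tau$ do not depend on $X$, we have in addition
\begin{gather*}
[\xi]\in k\eps^3\cP,\qquad[\sigma]\in g\eps^3\cP,\qquad
[W],[V]\in b\eps^{9/2}Q\cW,\\
[\Pi_2W]\in b\eps^5Q\cW,\qquad[F]\in b^2\eps^{17/2}\cS .
\end{gather*}
We now go through the five equations.

In \eqref{eq:FixB1}, the expression in square brackets lies in $gb\eps^6Q\cW$, by
Lemma~\ref{L.Pulse}(iii), \eqref{eq:Sizes} and \eqref{eq:N}. Its difference lies in
$gb\eps^{13/2}Q\cW$, the largest term being $(\sigma+\Gamma\tau)[W]$. The operator
$\mathcal I$ has size $(\eps g)^{-1}$.

In \eqref{eq:FixB2}, the operator $D_t-\sigma$ has size $g\eps$ and
$\Pi_2W=Q\Pi_2B\in b\eps^5Q\cW$. So the expression in square brackets and its
difference lie in $gb\eps^6Q\cW$. The prefactor $|\xi|^{-2\alpha}$ lies in
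$g^{-1}\cP$.

In \eqref{eq:FixA}, both $Y-HA'^2$ and its difference lie in $b^2\eps^9\cS$, and we
use \eqref{eq:A0}.

In \eqref{eq:Fixrho}, we have $\bD\cdot F\in gb\eps^7\cS$ and
$[\bD\cdot F]\in gb\eps^{15/2}\cS$. The other three terms of $J$, and their
differences, lie in $gb\eps^{10}\cS$.

In \eqref{eq:Fixp}, the expression in square brackets and its difference lie in
$kg\eps^7\cP$, by \eqref{eq:Eikonal} and \eqref{eq:Sizes}.

The resulting weights are collected below.
\[
\begin{array}{l|ccccc}
&A'&\Pi_1B&\Pi_2B&\varrho&p'\\ \hline
\text{definition of }\cX&b\eps^{9/2}&b\eps^5&b\eps^5&b\eps^6&k\eps^3\\
\cT X&b\eps^5&b\eps^5&b\eps^6&b\eps^6&k\eps^6\\
{[\cT X]}&b\eps^5&b\eps^{11/2}&b\eps^6&b\eps^{13/2}&k\eps^6
\end{array}
\]
All operations are local in $(t,z)$ and commute with the translations in
Definition~\ref{D.Profile}(b), so the conditions on supports, periodicity and time
independence are preserved. This proves the claim.
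\end{proof}

\begin{proof}[Proof of Proposition \ref{P.Profiles}]
Let $X_0=0$ and $X_{n+1}=\cT X_n$. By Claim~\ref{C.Contraction},
$X_{n+1}-X_n\in\eps^{n/2}\cX$. Lemma~\ref{L.Borel} gives $X\in\cX$ with
$X-X_n\in\eps^{n/2}\cX$ for every $n$. Then
\[
\cT X-X=(\cT X-\cT X_n)+(X_{n+1}-X)\in\eps^{(n+1)/2}\cX
\]
for every $n$. Thus $\cT X\equiv X$, which implies
\eqref{eq:PhaseEq}--\eqref{eq:MeanEq}.
\end{proof}

\section{Proof of the Main Theorems}\label{S.Proof}
It remains to turn the profiles into functions. One point needs care. A velocity
crossing the shock, however small, would put a surface measure into the source. We
therefore define all corrections through the potentials $R$ and $\psi$, so that by
\eqref{eq:Local} their velocities have no tails. The tails of the dissipation are
harmless, because they enter the equation linearly.

Fix the profiles given by Proposition~\ref{P.Profiles}. From now on they are
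evaluated at $\zeta=Z(t,z)$. We first integrate the frequencies to obtain phases.

\begin{Lem}\label{L.Phase}
For large $j$ there is a smooth function $\phi_j(t,z)$, defined on a neighborhood of
width $c\eps r$ of the support of $\chi_j\eta_j(Z)$, such that
$\partial_t\phi_j\equiv\omega_j$ and $\partial_z\phi_j\equiv p_j$, uniformly in $j$.
It is $2\pi$-periodic in $t$ if $\kappa=1$, and $2\pi$-periodic for $t\ge2$ if
$\kappa=0$.
\end{Lem}
\begin{proof}
For each center $t_0$ of $I_j$, consider the set
\[
O=\big\{(t,z):|Z(t,z)-t_0|<P_j/20,\ \ r_j/3<r(t_0,z)<3r_j\big\}.
\]
Different centers give disjoint sets. Suppose that $|Z-t_0|<P_j/20$ and that one of
$r(t,z)$, $r(t_0,z)$ is less than $4r_j$. Then $|t-t_0|\le Cr_j^{1-\beta-2\delta}$.
Since $|\lambda'|\le\lambda|\log\lambda|^2$, it follows that
$r(t,z)-r(t_0,z)=o(r_j)$. So the $j$th pulse profiles are defined on $O$, and the sets
$O$ cover the required neighborhood.

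As $\partial_tZ=1+o(1)$, we may use $(Z,z)$ as coordinates, and in them $O$ consists
of at most two rectangles. By \eqref{eq:PhaseEq}, the form $\omega\,dt+p\,dz$ has flat
exterior derivative. Define $\phi_j$ by integrating this form from the center of each
rectangle, first along $Z=t_0$ and then along $z=\text{const}$. By Stokes' theorem,
$d\phi_j$ differs from the form by a flat term. Where $\lambda=0$, the construction
commutes with $t\mapsto t+2\pi$.
\end{proof}

Let $\Phi_j=q_js+k_jy+\phi_j(t,z)$, and evaluate the $j$th pulse profiles at
$\varphi=\Phi_j$. With $j_0$ large, define
\begin{equation}\label{eq:Solution}
\theta=\bar\theta+\sum_{j\ge j_0}\theta_j,\qquad
\theta_j=\Delta\big(\chi_j^2R+\eta_j\psi_j\big),\qquad u=\cM\theta .
\end{equation}
Each $\theta_j$ is smooth and has mean zero. By \eqref{eq:Local}, both $\theta_j$ and
$u_j=\cM\theta_j$ are supported in $\{r_j/2<r<2r_j\}$. By the chain rule and
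Lemma~\ref{L.Phase}, $\partial_t$ and $\nabla$ act on evaluated pulse profiles as
$D_t+\omega\partial_\varphi$ and $\nabla^\sharp$, up to flat terms. Hence
\begin{equation}\label{eq:Pieces}
\theta_j\equiv\varrho_j+\eta_jW_j,\quad\text{where }\varrho_j=\bD\cdot\bD(\chi_j^2R),
\end{equation}
and
\begin{equation}\label{eq:Bounds}
|\theta_j|+|u_j|+k_j^{-1}\big(|\nabla\theta_j|+|\nabla u_j|\big)\le Cr_j^{\beta+3\delta}.
\end{equation}
In particular both series converge uniformly, and near $r=0$,
\begin{equation}\label{eq:Total}
\theta\equiv\Theta+\sum_j\eta_jW_j,\qquad u\equiv U+\sum_j\eta_jV_j .
\end{equation}

\begin{Prop}\label{P.Source}
The function $f=\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta$, defined on
$\{r>0\}$, extends to a smooth function on $\R\times\T^3$. Moreover,
$\Lambda\theta\in L^\infty_t(L^1(\T^3))$.
\end{Prop}
\begin{proof}
We begin with the non-local term.
\begin{Claim}\label{C.Tails}
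Let $\mathrm{err}_j=\Lambda\theta_j-\Lambda^\sharp\varrho_j-\eta_j\Lambda^\sharp W_j$.
Then $\|\mathrm{err}_j\|_{C^n(\R\times\T^3)}\le C_{n,N}\,r_j^N$ for all $n$ and $N$.
\end{Claim}
\begin{proof}
The flat term in \eqref{eq:Pieces} is supported where $r$ is comparable to $r_j$, so
its image under $\Lambda$ satisfies the bound. Expand $\eta_jW_j$ in a Fourier series
in $\varphi$. To the harmonic $l\ne0$ apply Lemma~\ref{L.Expansion} with
\[
\Phi=l\Phi_j,\qquad K=|l|k_j,\qquad\mu=r_j^{-1-2\delta}.
\]
Likewise, expand $\varrho_j$ in $\zeta$. Only harmonics with $|l|\ge c/P_j$ occur, and
we apply the lemma with
\[
\Phi=lZ,\qquad K=c|l|\,r_j^{-\beta-2\delta},\qquad\mu=r_j^{-1-\delta/2}.
\]
In both cases $\mu$ exceeds the size of the relevant derivatives by a power of $r_j$,
which absorbs the logarithms. In both cases $\mu/K\le Cr_j^{\delta/2}$, by
\eqref{eq:Separation} and the definition of $P_j$. So the errors are summable in $l$,
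and their sum is smaller than any given power of $r_j$ once enough terms are kept. By
\eqref{eq:Homog}, the terms that are kept are those in the definition of
$\Lambda^\sharp$. Derivatives falling on $\eta_j$ give flat terms, by
Lemma~\ref{L.Pulse}(i). This proves the claim for $n=0$. Each $C^n$ norm of
$\mathrm{err}_j$ is at most a fixed power of $1/r_j$, so the general case follows by
interpolation.
\end{proof}

By the claim, $\sum_j\mathrm{err}_j$ is smooth everywhere. The terms
$\Lambda^\sharp\varrho_j$ and $\eta_j\Lambda^\sharp W_j$ are supported where
$r_j/2<r<2r_j$, and are bounded by $Cr_j^{3\delta-1}$. So $\sum_j\Lambda\theta_j$
converges in $L^\infty_t(L^1)$. Also, $\bar\theta(t)$ is increasing for $|z|\le1/4$
and hence bounded in $BV$. Since $\alpha<1/2$, this bounds $\Lambda\bar\theta(t)$ in
$L^1$, and the second assertion follows.

The function $f-\sum_j\mathrm{err}_j$ is smooth on $\{r>0\}$, by Lemma~\ref{L.Flux} and
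because its remaining sums are locally finite there. It is enough to show that it is
flat, for then it extends smoothly by zero to $\{r=0\}$. Insert \eqref{eq:Total}. Waves
with different indices have disjoint supports, by \eqref{eq:Disjoint} for consecutive
indices and by the supports of the $\chi_j$ otherwise. Therefore
\begin{align*}
f-\sum_j\mathrm{err}_j\equiv{}&\partial_zE+D_t\varrho+\Lambda^\sharp\varrho+U\cdot\bD\Theta\\
&+\sum_j\eta_j\Big[D_tW+(\omega+U\cdot\xi)\partial_\varphi W+U\cdot\bD W
+V\cdot\bD\Theta+\Lambda^\sharp W+V\cdot\nabla^\sharp W\Big].
\end{align*}
By \eqref{eq:Eikonal} and \eqref{eq:WaveEq}, the bracket equals
$\overline{V\cdot\nabla^\sharp W}$ up to a flat term. By \eqref{eq:PhaseEq} the
components of $\nabla^\sharp$ commute up to flat terms, so that
$\nabla^\sharp\cdot V\equiv0$ and
$\overline{V\cdot\nabla^\sharp W}\equiv\bD\cdot\overline{VW}$. Thus the second line is
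$\bD\cdot F$ up to a flat term, and \eqref{eq:MeanEq} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:Shock} and \ref{Thm:Steady}]
The first step is to check that \eqref{eq:Solution} is an admissible solution of
\eqref{eq:Reduced}. The functions $\theta$ and $u$ are bounded, and smooth on
$\{r>0\}$. In particular $\theta$ is continuous in time with values in $L^2$. For
$S\in C^1$, identity \eqref{eq:Renorm} holds pointwise on $\{r>0\}$, and its right side
is locally integrable by Proposition~\ref{P.Source}. Multiply a test function by
$1-\chi_*(r/\rho)$ and let $\rho\to0$. The derivatives of this cutoff are supported
where $\rho/4\le r\le\rho/2$, and in particular in $|z|\le\rho$. There its
$t$-derivative is $O(|\log\rho|^2)$ and its $z$-derivative is $O(1/\rho)$. Since the
mean flow is tangent to the layers, \eqref{eq:Bounds} gives $|u_3|\le C\rho^{3\delta}$
on that set. The error is thus $O(\rho|\log\rho|^2+\rho^{3\delta})$, and
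\eqref{eq:Renorm} holds in the sense of distributions.

The second step is to describe the singularity. Where $\lambda=0$ we have $r=|z|$, and
\eqref{eq:Mean} and \eqref{eq:Bounds} give
\[
\theta=\sgn(z)|z|^\beta\big(1+L^{-1}+O(|z|^{3\delta})\big).
\]
Suppose that $\beta>0$, and let $\beta'=2\alpha\beta/(1-\beta)<\beta$. By
\eqref{eq:Gradient}, $\bar\theta(t)$ is bounded in $C^\beta$. Since
$k_j^{2\alpha}\le Cr_j^{\beta-1}$, we have $k_j^{\beta'}\le Cr_j^{-\beta}$. Interpolating
in \eqref{eq:Bounds} shows that the spatial $C^{\beta'}$ norms of $\theta_j$ and $u_j$
are at most $Cr_j^{3\delta}$, which is summable. Finally, by Definition~\ref{D.Profile}
and Lemma~\ref{L.Phase}, both $\theta$ and $f$ are $2\pi$-periodic in $t$, for $t\ge2$
if $\kappa=0$ and for all $t$ if $\kappa=1$.

The last step is to return to the original coordinates. Set
\[
s=3x_3-4x_1,\qquad y=5x_2,\qquad z=3x_1+4x_3,\qquad c_0=5^{2\alpha-1}.
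\]
This substitution has an integer matrix, so it maps periodic functions to periodic
functions. The matrix is $5$ times an orthogonal matrix which sends $\mathbf e_3$ to
$e$. So the substitution turns $\cM$ into Darcy's law \eqref{eq:Darcy}.

For Theorem~\ref{Thm:Shock}, take $\kappa=0$. Multiply $\theta$ by a smooth function of
time which vanishes at $t=0$ and equals $1$ for $t\ge1/2$. As $\theta$ is smooth for
$t<1$, the source remains smooth. Then $c_0\,\theta(5^{2\alpha}t,s,y,z)$ solves
\eqref{eq:Main}--\eqref{eq:Darcy} with the source $5^{4\alpha-1}f(5^{2\alpha}t,s,y,z)$,
and has all of the stated properties with $T=5^{-2\alpha}$.

For Theorem~\ref{Thm:Steady}, take $\kappa=1$. Then $c_0\,\theta(5x_4,s,y,z)$ is the
required steady solution, with the source $5^{4\alpha-1}f(5x_4,s,y,z)$. The term
$\partial_t\theta$ in \eqref{eq:Reduced} becomes the transport by $c_0\mathbf e_4$. In
both cases, higher dimensions are covered by taking functions which do not depend on
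the remaining variables.
\end{proof}

\end{document}
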